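\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CM}{\mathcal M}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\unif}{\mathrm{unif}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\mes}{mes}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Absence of embedded eigenvalues]
{Absence of embedded eigenvalues for planar elliptic operators
with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

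\begin{abstract}
We consider the operator $\rho^{-1}(-\dv A\nabla+V)$ in the plane, with
real measurable coefficients. We show that it has no positive eigenvalues
if the averages of $|A-I|+|\rho-1|+|V|$ over unit discs are bounded by the
sum of an $L^{3/2}$-function and a function of order $o(|x|^{-1})$. The
uniformly elliptic matrix $A$ need not be continuous, and need not tend to
$I$ pointwise. Both decay conditions are optimal, and the statement has no
analogue in higher dimensions. In the short-range case we also obtain the
limiting absorption principle at every positive energy and asymptotic
completeness. The proof uses isothermal coordinates which depend on the
eigenfunction.
\end{abstract}

\maketitle

\section{Introduction}

A medium which becomes homogeneous at infinity fast enough is not expected
to trap waves. In spectral terms, the operator
\begin{equation}\label{H:eq}
H=\frac1\rho\bigl(-\dv A\nabla+V\bigr)
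\end{equation}
in $\R^d$ should have no positive eigenvalues if $A-I$, $\rho-1$ and $V$
decay. The subject goes back to F.~Rellich \cite{Re}. For the
Schr\"odinger operator $-\Delta+V$, T.~Kato \cite{Ka} excluded positive
eigenvalues under the condition $V=o(|x|^{-1})$. Integral conditions on $V$
were introduced by A.~Ionescu and D.~Jerison \cite{IJ}, and the optimal
one, $V\in L^{(d+1)/2}$, is due to H.~Koch and D.~Tataru \cite{KT}. The
corresponding scattering theories are developed in \cite{Ag}, \cite{AH} and
\cite{IS}.

Perturbations of the leading coefficient are more delicate. They are
treated, for instance, in \cite{KT} and \cite{ISk}, under assumptions which
control the derivatives of $A$ at infinity. If $d\ge3$, some smoothness is
unavoidable: N.~Filonov \cite{Fi} constructed a H\"older continuous matrix
$A$ for which $-\dv A\nabla$ has a compactly supported eigenfunction, and
one can set $A=I$ away from its support.

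In the plane this obstruction is absent, since unique continuation holds
for every measurable uniformly elliptic $A$, see \cite{Al}. Combined with
the results above, this settles the case where $A$ is rough only in a
bounded region. That is the usual setting in the study of discontinuous
media, see \cite{BA}, \cite{GPS}, \cite{CS}. To the best of our knowledge,
for planar coefficients which remain rough up to infinity the question was
open, even under the assumption $|A-I|\le C|x|^{-1-\epsilon}$. Carleman
estimates alone do not answer it. A perturbation of the principal part can
be absorbed in such an estimate only for a limited range of the large
parameter, which gives fast decay of an eigenfunction but not its
vanishing.

The purpose of this paper is to show that in dimension two the decay
conditions of Kato and of Koch and Tataru are sufficient for all three
coefficients in \eqref{H:eq}, with no smoothness assumptions. Moreover,
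they need to hold only for the averages over unit discs. Thus the medium
may contain infinitely many inclusions of arbitrary shape and of any fixed
contrast, as long as they occupy a fraction $o(|x|^{-1})$ of the area near
$x$, or have finite total area. In the short-range case we deduce that the
positive part of $H$ is unitarily equivalent to $-\Delta$.

The central step of the proof removes $A$ from the equation. For a given
real solution $u$ one can replace $A$ by a matrix of determinant one without
changing the flux $A\nabla u$, and then pass to the isothermal coordinates
of the new matrix. Such solution-dependent reductions go back to L.~Bers and
L.~Nirenberg \cite{BN}; they were applied to unique continuation in
\cite{Al} and to Landis' conjecture in \cite{KSW}, \cite{LMNN}. The effect
of a global isothermal change on the lower order coefficients, for a merely
measurable metric, was described by E.~Shargorodsky and A.V.~Sobolev
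\cite{SS}. We need in addition to know how fast the Jacobian tends to $1$.
Our estimate loses a little in both critical exponents, so that \cite{Ka}
and \cite{KT} do not apply to the transformed equation. For this reason we
first prove, in the original coordinates, that $u$ decays faster than any
exponential. Here we rely on the Carleman estimate of \cite{KT}. For
solutions with such decay a uniqueness theorem holds under conditions which
leave room for the loss.

Section \ref{main:sect} introduces the notation and states the results
(Theorems \ref{eigen:thm} and \ref{lap:thm}). Local estimates and the
super-exponential decay are obtained in Section \ref{prelim:sect}. In
Section \ref{iso:sect} we describe the change of variables (Theorem
\ref{change:thm}) and prove Theorem \ref{eigen:thm}. Theorem \ref{lap:thm}
is proved in Section \ref{lap:sect}. The construction of the coordinates is
left to Section \ref{qc:sect}.

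\section{Main results}\label{main:sect}

\subsection{Notation}

\textsl{Local norms.}
We write $D(x,r)$ for the open disc with centre $x$ and radius $r$, and
$\jap x=(1+|x|^2)^{1/2}$. For $r\ge1$ put
\[
[F]_r(x)=\int_{D(x,r)}|F|\,dy,\qquad N_rv(x)=\|v\|_{L^2(D(x,r))}.
\]
Two elementary inequalities will be used without comment:
\begin{equation}\label{cover:eq}
[F]_r(x)\le\sum_j[F]_{r'}(x+y_j),\qquad
[F]_r(x)\le\frac1\pi\int_{D(x,1)}[F]_{r+1}\,dy.
\end{equation}
Here $\{y_j\}$ is a finite set depending on $r,r'$ only. They hold equally
for $N_rv$ and for $L^\infty$-norms over discs. By \eqref{cover:eq} and
Young's inequality, the $L^s(\R^2)$-norm of any of these functions controls
its $L^t(\R^2)$-norm for $t\ge s$.

\textsl{Function spaces.}
The class $L^p_{\unif}$ consists of functions whose $L^p$-norms over unit
discs are bounded. We write $F\in\CM(q,\gamma)$ if
\[
[F]_1\le a+C\jap x^{-\gamma}\quad\text{with some } a\in L^q(\R^2).
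\]
Let $O_0=D(0,1)$ and $O_j=\{2^{j-1}\le|x|<2^j\}$, $j\ge1$. The
Agmon--H\"ormander spaces are defined by the norms
\[
\|g\|_{\CB}=\sum_j2^{j/2}\|g\|_{L^2(O_j)},\qquad
\|v\|_{\CB^*}=\sup_j2^{-j/2}\|v\|_{L^2(O_j)}.
\]
We set $X=L^{6/5}+\CB$, $X^*=L^6\cap\CB^*$, and
\[
\|v\|_Y=\|v\|_{L^6}+\|\jap x^{-1/2}v\|_{L^2}.
\]
The letter $C$ denotes constants which may change from line to line.

\textsl{Coefficients.}
Throughout the paper $A$ is a real symmetric measurable $2\times2$ matrix,
and $\rho,V$ are real measurable functions on $\R^2$, such that
\begin{equation}\label{coef:eq}
C^{-1}I\le A\le CI,\qquad C^{-1}\le\rho\le C,\qquad
V\in L^p_{\unif}\ \text{ for some } p>1.
\end{equation}
The form
\[
\int\bigl(A\nabla u\cdot\overline{\nabla u}+V|u|^2\bigr)dx,
\qquad u\in H^1(\R^2),
\]
is closed and semibounded in $L^2(\rho\,dx)$, and $H$ is the associated
self-adjoint operator. Its spectral measure is denoted by $\Pi$. Further,
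$H_0=-\Delta$ in $L^2(dx)$, $R_0(z)=(H_0-z)^{-1}$, and
$\mathcal J:L^2(dx)\to L^2(\rho\,dx)$ is the identity map. The size of the
perturbation is measured by
\[
P=|A-I|+|\rho-1|+|V|.
\]

\begin{cond}\label{decay:cond}
There exist a non-negative $a\in L^{3/2}(\R^2)$ and a bounded
non-increasing function $b\ge0$ with $rb(r)\to0$ as $r\to\infty$, such that
\[
[P]_1(x)\le a(x)+b(|x|).
\]
\end{cond}

The perturbation is called \textsl{short-range} if one can choose $b$ with
$\int_0^\infty b\,dr<\infty$. By \eqref{cover:eq}, these conditions and the
classes $\CM(q,\gamma)$ do not change if $[\,\cdot\,]_1$ is replaced by
$[\,\cdot\,]_r$. Moreover, $[P]_r$ is bounded and tends to zero at
infinity. In particular, $a$ may be assumed bounded.

\subsection{Results}

\begin{thm}\label{eigen:thm}
Assume \eqref{coef:eq} and Condition \ref{decay:cond}. Let $\lambda>0$,
$R_0\ge1$, and let $u\in H^1_{\loc}$ satisfy
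\begin{equation}\label{main:eq}
-\dv(A\nabla u)+Vu=\lambda\rho u\quad\text{in }\ \Omega=\{|x|>R_0\}.
\end{equation}
If $|x|^{\delta-1/2}u\in L^2(\Omega)$ for some $\delta>0$, then $u=0$ in
$\Omega$. Moreover, $H$ has no positive eigenvalues.
\end{thm}

\begin{thm}\label{lap:thm}
Assume in addition that the perturbation is short-range.
\begin{itemize}
\item[(i)] For every compact interval $\Lambda\subset(0,\infty)$,
\begin{equation}\label{lap:eq}
\|N_1(H-z)^{-1}g\|_{X^*}\le C_\Lambda\|N_1g\|_X,\qquad
\re z\in\Lambda,\ \ 0<|\im z|\le1.
\end{equation}
In particular, for these $z$ the resolvent is uniformly bounded from $\CB$
to $\CB^*$, and the spectrum of $H$ on $(0,\infty)$ is purely absolutely
continuous.
\item[(ii)] The strong limits
$W_\pm=\lim_{t\to\pm\infty}e^{itH}\mathcal Je^{-itH_0}$ exist and map
$L^2(dx)$ isometrically onto the range of $\Pi((0,\infty))$.
\end{itemize}
\end{thm}

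If $V=0$, then $H\ge0$ and $\ker H=\{0\}$. Hence we have

\begin{cor}\label{acoustic:cor}
Let $A,\rho$ satisfy \eqref{coef:eq}, and let $|A-I|+|\rho-1|$ be bounded
by the sum of an $L^{3/2}$-function and $C\jap x^{-1-\epsilon}$,
$\epsilon>0$. Then $-\rho^{-1}\dv A\nabla$ is unitarily equivalent to
$-\Delta$.
\end{cor}

The corollary applies whenever $A=I$ and $\rho=1$ outside a set of finite
measure. It also covers the Laplace--Beltrami operator of a measurable
metric $\mathsf g$ with $C^{-1}I\le\mathsf g\le CI$ and
$\mathsf g-I\in L^{3/2}$. An example is the graph of any Lipschitz function
with gradient in $L^3(\R^2)$.

\begin{rem}
Neither part of Condition \ref{decay:cond} can be relaxed. By
\cite[Theorem 2.1]{FS}, which simplifies an example from \cite{IJ}, there
are real potentials with $|V_j|\le C(j+|x_1|+x_2^2)^{-1}$ such that $1$ is
an eigenvalue of $-\Delta+V_j$. For large $j$ put $\rho=1-V_j$. Then $1$ is
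an eigenvalue of the Laplacian $-\rho^{-1}\Delta$ of the metric
$\rho|dx|^2$. At the same time $\rho-1=O(|x|^{-1})$, and $\rho-1\in L^q$
for every $q>3/2$.
\end{rem}

\section{Preliminary estimates}\label{prelim:sect}

From now on \eqref{coef:eq} and Condition \ref{decay:cond} are assumed. We
write
\[
Q=A-I,\qquad n=z\rho-V,\qquad m=[P]_4,
\]
where $z$ ranges over a fixed bounded subset of $\C$, so that
$|n-z|\le CP$. The functions $a,b$ are chosen so that
$m(x)\le a(x)+b(|x|)$.

\subsection{Reduction to the free equation}

Consider the equation
\begin{equation}\label{inhom:eq}
\dv(A\nabla v)+nv=g_0+g_1+\dv\mathbf g,
\end{equation}
and put
\begin{align*}
M(x)&=N_4v(x)+\|g_0\|_{L^\infty(D(x,4))},\\
\CE(x)&=N_4g_1(x)+\|\mathbf g\|_{L^\infty(D(x,4))}.
\end{align*}
The next lemma says that the strength of the perturbation in a disc is
proportional to its $L^1$-norm, whatever the contrast. Estimates of this
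kind are familiar from the theory of inclusions of small volume \cite{CV}.

\begin{lem}\label{local:lem}
Let $D_r=D(x,r)$, and let $v\in H^1(D_4)$ satisfy \eqref{inhom:eq}. Then,
with $M,\CE,m$ evaluated at $x$,
\begin{gather}
\|v\|_{L^\infty(D_3)}+\|\nabla v\|_{L^2(D_3)}\le C(M+\CE),
\label{bounded:eq}\\
\int_{D_1}\bigl(|Q||\nabla v|^2+P|v|^2\bigr)dy\le C(mM^2+\CE^2).
\label{strength:eq}
\end{gather}
\end{lem}

\begin{proof}
Caccioppoli's inequality bounds $v$ in $H^1(D_{7/2})$, and hence $nv$ in
$L^t(D_{7/2})$ with some $t>1$. Now \eqref{bounded:eq} follows from the
local boundedness theorem \cite[Theorem 8.17]{GT}, applied to $\re v$ and
$\im v$.

Put $G=g_1+\dv\mathbf g-(n-z)v$. Interpolating between $L^1$ and $L^p$, we
get $\|n-z\|_{L^s(D_3)}\le Cm^{1/2}$ for $s=2p/(p+1)>1$. Since
$L^s(D_3)\subset H^{-1}(D_3)$ and $m$ is bounded,
\[
\|G\|_{H^{-1}(D_3)}\le C(m^{1/2}M+\CE).
\]
Write $v=v_0+v_1$, where $v_1\in H^1_0(D_3)$ solves
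$\Delta v_1=G-\dv(Q\nabla v)$. The Dirichlet Green function of $D_3$ has
gradient bounded by $C|y-y'|^{-1}$, and
$\|Q\nabla v\|_{L^1(D_3)}\le Cm^{1/2}(M+\CE)$. Therefore
\[
\|v_1\|_{L^1(D_3)}\le C(m^{1/2}M+\CE).
\]
As $\Delta v_0=g_0-zv$ is bounded, we also have
$\|\nabla v_0\|_{L^\infty(D_2)}\le C(M+\CE)$. Now rewrite the equation for
$v_1$ as
\[
\dv(A\nabla v_1)=G-\dv(Q\nabla v_0).
\]
The norm of the right-hand side in $H^{-1}(D_2)$ is at most
$C(m^{1/2}M+\CE)$. Test this equation with $\chi^8\overline{v_1}$, where
$\chi\in C_0^\infty(D_2)$, $0\le\chi\le1$ and $\chi=1$ on $D_1$. The
commutator term is bounded by means of
\[
\int\chi^6|v_1|^2\le\|\chi^4v_1\|_{L^3}^{3/2}\|v_1\|_{L^1}^{1/2}
\le\epsilon\|\nabla(\chi^4v_1)\|_{L^2}^2+C_\epsilon\|v_1\|_{L^1}^2.
\]
We obtain $\|\nabla v_1\|_{L^2(D_1)}\le C(m^{1/2}M+\CE)$. Together with the
uniform bounds on $\nabla v_0$ and $v$, this gives \eqref{strength:eq}.
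\end{proof}

Let $\psi_\eta$ be a standard mollifier supported in $D(0,\eta)$,
$\eta\le1$.

\begin{lem}\label{mollify:lem}
For every $\kappa>0$ there exist $\eta$ and $C_\kappa$ with the following
property. Let $v\in H^1_{\loc}(\R^2)$ satisfy \eqref{inhom:eq} with
$g_0=0$, and let $w=\psi_\eta*v$. Then
\begin{equation}\label{free:eq}
|(\Delta+z)w|\le C_\kappa(mN_4v+\CE).
\end{equation}
Moreover, let $Z=Y$ or $Z=X^*$, and let $\omega>0$ satisfy
$|\nabla\ln\omega|\le\kappa$. If $\omega N_4v\in Z$, then
\begin{equation}\label{recover:eq}
\|\omega N_4v\|_Z\le C_\kappa\bigl(\|\omega w\|_Z+\|\omega\CE\|_Z\bigr).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{bounded:eq},
$N_1(v-w)\le\eta N_2(\nabla v)\le C\eta(N_4v+\CE)$. Translations by bounded
vectors are bounded in $Z$ and change $\omega$ by a bounded factor. Also
$\|N_1F\|_Z\le C\|F\|_Z$. Hence, with constants independent of $\eta$,
\[
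\|\omega N_4v\|_Z\le C_\kappa\|\omega N_1v\|_Z
\le C_\kappa\bigl(\|\omega w\|_Z+\eta\|\omega N_4v\|_Z
+\|\omega\CE\|_Z\bigr).
\]
Fixing a small $\eta$, we get \eqref{recover:eq}. Next,
\[
(\Delta+z)w=\psi_\eta*\bigl(g_1+\dv\mathbf g-(n-z)v-\dv(Q\nabla v)\bigr).
\]
The Cauchy--Schwarz inequality and \eqref{strength:eq} give
$[Q\nabla v]_1+[Pv]_1\le C(mN_4v+\CE)$, which implies \eqref{free:eq}.
\end{proof}

\subsection{Decay of solutions}

We use the following Carleman estimate.

\begin{prop}[Koch--Tataru]\label{kt:prop}
Let $\lambda>0$, $\delta\in(0,1/4]$, and let $\omega(x)=e^{h(\ln|x|)}$,
where
\[
h(0)=2\tau,\qquad
h'(t)=\delta+(\tau e^{t/2}-\delta)\frac{\tau^2}{\tau^2+\epsilon e^t}.
\]
There is a constant $C$ such that for all sufficiently large $\tau$ and all
$\epsilon\in(0,\epsilon_0]$, with $\epsilon_0>0$ fixed,
\[
\|\omega w\|_Y\le
C\bigl(\||x|^{1/2}\omega F_1\|_{L^2}+\|\omega F_2\|_{L^{6/5}}\bigr)
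\]
whenever $w\in C_0^\infty(\{|x|>1\})$ and $(\Delta+\lambda)w=F_1+F_2$.
\end{prop}

This is a weakened form of \cite[Proposition 4]{KT}, with constant
long-range potential and $\tau_1=\delta$. We have dropped the gain of
derivatives, and replaced the weight in the $L^2$-terms by its lower bound
$\delta^{1/4}|x|^{-1/2}$.

\begin{lem}\label{decay:lem}
Under the conditions of Theorem \ref{eigen:thm}, $u(x)=O(e^{-\kappa|x|})$
as $|x|\to\infty$, for every $\kappa>0$.
\end{lem}

\begin{proof}
We may assume that $\delta\le1/4$. Fix $\kappa\ge1$, take $z=\lambda$, and
let $\tau=\kappa R^{1/2}$ with a large $R$. For $|x|\ge R/2$ the weight of
Proposition \ref{kt:prop} satisfies
$|\nabla\ln\omega|\le\tau|x|^{-1/2}\le2\kappa$. We continue it as a
constant to the disc $|x|<R/2$, where all the functions below vanish.

Let $\chi_R$ be a smooth cut-off with $\chi_R=0$ for $|x|\le R$,
$\chi_R=1$ for $|x|\ge R+1$, and $|\nabla\chi_R|\le C$. Let
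$\chi\in C_0^\infty(D(0,2))$ equal $1$ on $D(0,1)$. For $T>2R$ put
$\zeta=\chi_R\,\chi(\cdot/T)$. The compactly supported function $v=\zeta u$
satisfies \eqref{inhom:eq} with $g_0=0$, $g_1=A\nabla u\cdot\nabla\zeta$
and $\mathbf g=uA\nabla\zeta$. By \eqref{bounded:eq},
\begin{equation}\label{error:eq}
\CE\le C\bigl(\mathbf 1_{\{R-4\le|x|\le R+5\}}
+T^{-1}\mathbf 1_{\{T-4\le|x|\le2T+4\}}\bigr)N_8u .
\end{equation}
Apply Lemma \ref{mollify:lem}, with $2\kappa$ in place of $\kappa$, and
then Proposition \ref{kt:prop} with $|F_2|\le C_\kappa aN_4v$ and
$|F_1|\le C_\kappa(bN_4v+\CE)$. By \eqref{cover:eq} we have
$\|\omega\CE\|_Y\le C_\kappa\|\omega\CE\|_{L^2}$. H\"older's inequality now
gives
\begin{align*}
\|\omega N_4v\|_Y\le{}&
C_\kappa\Bigl(\|a\|_{L^{3/2}(|x|>R/2)}+\sup_{r>R/2}rb(r)\Bigr)
\|\omega N_4v\|_Y\\
&+C_\kappa\||x|^{1/2}\omega\CE\|_{L^2}.
\end{align*}
The constant does not depend on $R,T,\epsilon$. So for $R\ge R_\kappa$ the
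first term on the right can be absorbed.

For fixed $\epsilon$ and $\tau$ we have $\omega=O(|x|^\delta)$. Hence the
contribution of the second term in \eqref{error:eq} is
$O(\||x|^{\delta-1/2}u\|_{L^2(|x|>T/2)})$, and it vanishes as
$T\to\infty$. Next let $\epsilon\to0$, so that $\omega$ increases to
$e^{2\tau|x|^{1/2}}$ for $|x|\ge R/2$. By Fatou's lemma,
\[
\|e^{2\kappa(R|x|)^{1/2}}N_4(\chi_Ru)\|_{L^6}\le C_\kappa Re^{2\kappa R}.
\]
Consequently $N_3u(x)\le C_\kappa Re^{-4\kappa R}$ for $|x|=9R$. Since
$R\ge R_\kappa$ and $\kappa$ are arbitrary, it remains to use
\eqref{bounded:eq}.
\end{proof}

\section{Isothermal coordinates. Proof of Theorem \ref{eigen:thm}}
\label{iso:sect}

\subsection{Change of variables}

We denote by $Df$ the Jacobian matrix of a map $f$, and put $J_f=\det Df$.
If $f$ is a quasi-conformal homeomorphism of the plane, then so is
$f^{-1}$, and $J_f>0$ a.e. Composition with $f$ preserves $H^1_{\loc}$, and
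the chain rule and the change of variables formula hold; see
\cite[Ch.~3]{AIM}. The following theorem is proved in Section
\ref{qc:sect}.

\begin{thm}\label{change:thm}
Let $u\in H^1_{\loc}(\Omega)$ be real-valued. Then there exist $R>R_0$ and
a quasi-conformal homeomorphism $f$ of $\R^2$ with $f(0)=0$, such that
\begin{itemize}
\item[(i)] $Df\,A\nabla u=J_f\,(Df^T)^{-1}\nabla u$ for a.a. $|x|>R$;
\item[(ii)] $|f(x)-f(y)-(x-y)|\le\frac1{10}(|x-y|+1)$ for all $x,y$;
\item[(iii)] $J_f-1\in\CM(7/4,3/4)$;
\item[(iv)] $J_{f^{-1}}\in L^t_{\unif}$ for some $t>1$.
\end{itemize}
\end{thm}

\begin{lem}\label{transform:lem}
Let $u$ be a real solution of \eqref{main:eq}, let $f$ be as in Theorem
\ref{change:thm}, and let $\varphi=f^{-1}$. Then outside a disc the function
$U=u\circ\varphi$ satisfies
\begin{equation}\label{flat:eq}
\Delta U+\lambda U=WU,
\end{equation}
where $W\in\CM(7/4,3/4)\cap L^s_{\unif}$ for some $s\in(1,2)$.
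\end{lem}

\begin{proof}
Let $n=\lambda\rho-V$, and let $\Phi$ be a smooth function with compact
support in $f(\{|x|>R\})$. Since $\nabla u=Df^T(\nabla U\circ f)$, property
(i) gives
\[
\int\nabla U\cdot\nabla\Phi\,dy=\int A\nabla u\cdot\nabla(\Phi\circ f)\,dx
=\int nu\,(\Phi\circ f)\,dx.
\]
Thus \eqref{flat:eq} holds with $W=\lambda-(n\circ\varphi)J_\varphi$.

By (ii), both $f$ and $\varphi$ map each unit disc into the disc of radius
$2$ about the image of its centre, and
$C^{-1}\jap y\le\jap{\varphi(y)}\le C\jap y$. The function
$F=\lambda J_f-n=\lambda(J_f-1)-(n-\lambda)$ belongs to $\CM(7/4,3/4)$.
Write $[F]_3\le a_1+C\jap x^{-3/4}$ with $0\le a_1\in L^{7/4}$. Changing
variables and using \eqref{cover:eq}, we find
\[
[W]_1(y)\le[F]_2(\varphi(y))\le[a_1]_1(\varphi(y))+C\jap y^{-3/4}.
\]
Moreover,
\[
\int\bigl([a_1]_1\circ\varphi\bigr)^{7/4}dy
\le C\int a_1(x)^{7/4}\mes f(D(x,1))\,dx<\infty.
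\]
Hence $W\in\CM(7/4,3/4)$. Finally we apply H\"older's inequality as in
\cite[Sect.~4]{SS}. For a unit disc $D$ and $1<s<p$,
\[
\int_D|n\circ\varphi|^sJ_\varphi^s\,dy\le
\Bigl(\int_{\varphi(D)}|n|^pdx\Bigr)^{s/p}
\Bigl(\int_DJ_\varphi^{s(p-1)/(p-s)}dy\Bigr)^{1-s/p}.
\]
By (iv), this is bounded uniformly in $D$ if $s$ is close to $1$.
\end{proof}

\subsection{Uniqueness for the transformed equation}

We need a bound for Faddeev's Green function \cite{Fa}. It is well known,
and we include the short proof.

\begin{lem}\label{green:lem}
Let $\kappa\ge\max(1,\lambda^{1/2})$ and $\mathbf e\in\R^2$,
$|\mathbf e|=1$. Let $K$ be the inverse Fourier transform of $1/\ell$, where
\[
\ell(\xi)=\kappa^2+\lambda-|\xi|^2-2i\kappa\,\mathbf e\cdot\xi.
\]
Then $|K(y)|\le C_\alpha(\kappa|y|)^{-\alpha}$ for every $\alpha\in(0,1]$.
\end{lem}

\begin{proof}
We may take $\mathbf e=(1,0)$. Put $k=(\kappa^2+\lambda)^{1/2}$ and
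$\beta=\kappa/k\in[1/2,1]$. Then $K(y)=K_\beta(ky)$, where $K_\beta$
corresponds to the symbol $1-|\xi|^2-2i\beta\xi_1$. This symbol vanishes
only at $(0,\pm1)$, and at these points its real differential is
invertible, uniformly in $\beta$. Decompose its reciprocal by a smooth
dyadic partition of unity and integrate by parts twice. For $j\ge0$, the
part at distance about $2^{-j}$ from the zeros contributes at most
$C2^{-j}(1+2^{-j}|y|)^{-2}$ to $K_\beta(y)$. The remaining part with
$\jap\xi$ of order $2^j$ contributes at most $C(1+2^j|y|)^{-2}$. Summing
over $j$, we get $|K_\beta(y)|\le C|y|^{-1}$ for $|y|\ge1$, and
$|K_\beta(y)|\le C\ln(2/|y|)$ for $|y|\le1$.
\end{proof}

In the next proof the linear weight is chosen according to the solution, an
idea used in a more elaborate form by T.~Wolff \cite{Wo}.

\begin{lem}\label{flat:lem}
Let $W\in\CM(7/4,3/4)\cap L^s_{\unif}$, $1<s<2$. Let $U\in H^1_{\loc}$ be a
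continuous solution of \eqref{flat:eq} outside a disc, such that
$U=O(e^{-\kappa|y|})$ for every $\kappa$. Then $U=0$ outside a larger disc.
\end{lem}

\begin{proof}
Multiplying $U$ by a cut-off, we obtain a continuous function $v$ on $\R^2$
which equals $U$ near infinity and satisfies $(\Delta+\lambda)v=Wv+F$. Here
$F\in L^2$ is supported in some disc $D(0,R_1)$.

For a large $\kappa$ let $y_0$ be a point where $e^{\kappa|y|}|v(y)|$
attains its maximum $M_\kappa$. Choose a unit vector $\mathbf e$ with
$\mathbf e\cdot y_0=|y_0|$. The symbol of
$e^{\kappa\mathbf e\cdot y}(\Delta+\lambda)e^{-\kappa\mathbf e\cdot y}$ is
$\ell$. Both $e^{\kappa\mathbf e\cdot y}v$ and
$e^{\kappa\mathbf e\cdot y}(Wv+F)$ lie in $L^1\cap L^s$, and
$1/\ell\in L^1+L^2$. Taking Fourier transforms, we obtain
\[
e^{\kappa\mathbf e\cdot y}v=K*\bigl(e^{\kappa\mathbf e\cdot y}(Wv+F)\bigr).
\]
Both sides are continuous, since $K\in L^{s'}$, where $1/s+1/s'=1$. Put
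$\Theta(y)=e^{\mathbf e\cdot y-|y|}\le1$. Then
$e^{\kappa\mathbf e\cdot y}|v|\le M_\kappa\Theta^\kappa\le M_\kappa\Theta$.
Evaluation at $y_0$ gives
\begin{equation}\label{max:eq}
M_\kappa\le M_\kappa\int|K(y_0-y)|\,|W(y)|\,\Theta(y)\,dy+Ce^{\kappa R_1}.
\end{equation}

By Lemma \ref{green:lem} and H\"older's inequality, the integral over
$D(y_0,1)$ does not exceed $C\kappa^{-\alpha}$ with $\alpha=1/s'$. The
functions $\Theta$ and $\jap{y-y_0}$ change by a bounded factor on a unit
disc. So the rest of the integral is at most
\[
\frac C\kappa\int\bigl(a_2(y)+\jap y^{-3/4}\bigr)
\frac{\Theta(y)}{\jap{y-y_0}}\,dy,\qquad a_2\in L^{7/4}.
\]
The term with $a_2$ is bounded uniformly in $y_0$, because
$\jap y^{-1}\in L^{7/3}$. For the other term we use polar coordinates. The
integral of $\Theta$ over the circle $|y|=r$ equals
\[
r\int_{-\pi}^{\pi}e^{-r(1-\cos\theta)}d\theta\le C\jap r^{1/2}.
\]
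Hence this term is bounded by
$C\int_0^\infty\jap r^{-1/4}\jap{r-|y_0|}^{-1}dr$. H\"older's inequality
with exponents $5$ and $5/4$ bounds the last integral uniformly in $y_0$.

Thus the integral in \eqref{max:eq} is less than $1/2$ for large $\kappa$,
and so $|v(y)|\le Ce^{\kappa(R_1-|y|)}$. Letting $\kappa\to\infty$, we
conclude that $v=0$ for $|y|>R_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen:thm}]
The coefficients are real, so we may assume that $u$ is real. It is
continuous by the De Giorgi--Nash theorem. By Lemma \ref{decay:lem} and
Theorem \ref{change:thm}(ii), the function $U=u\circ f^{-1}$ decays faster
than any exponential. Lemmas \ref{transform:lem} and \ref{flat:lem} show
that $U$, and hence $u$, vanishes near infinity.

By \cite{Al}, a real solution of $\dv(A\nabla u)+nu=0$ in a connected open
subset of the plane, with measurable uniformly elliptic $A$ and
$n\in L^p_{\loc}$, $p>1$, vanishes identically if it vanishes on a disc.
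Hence $u=0$ in $\Omega$. If $u$ is an eigenfunction of $H$, the same result
applied in $\R^2$ gives $u=0$ everywhere.
\end{proof}

\section{Proof of Theorem \ref{lap:thm}}\label{lap:sect}

In this section the perturbation is short-range. Then
$\sum_j2^j\sup_{O_j}b<\infty$, and by H\"older's inequality
\begin{equation}\label{tail:eq}
\|\mathbf 1_{\{|x|>R\}}\,m\phi\|_X\le\varepsilon(R)\|\phi\|_{X^*},
\qquad\varepsilon(R)\to0\ \text{ as }R\to\infty.
\end{equation}

\subsection{Limiting absorption}

We follow the scheme of Agmon \cite{Ag}, with the estimates of A.~Ionescu
and W.~Schlag as input. The next statement is contained in
\cite[Theorems 1.1 and 1.2]{IS}, where the estimates also gain derivatives.

\begin{prop}\label{is:prop}
Let $\Lambda\subset(0,\infty)$ be compact.
\begin{itemize}
\item[(i)] The operators $R_0(z):X\to X^*$ are uniformly bounded for
$\re z\in\Lambda$, $0<|\im z|\le1$.
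\item[(ii)] Let $\omega_\gamma=(1+|x|^2)/(1+\gamma|x|^2)$ and
$\lambda\in\Lambda$. Suppose that $w$ and all its derivatives belong to
$X^*$, and that $R^{-1}\int_{|x|<R}|w|^2dx\to0$ as $R\to\infty$. Then
\[
\|\omega_\gamma w\|_{X^*}\le C\|\omega_\gamma(\Delta+\lambda)w\|_X
\]
with $C$ independent of $\gamma\in(0,1]$.
\end{itemize}
\end{prop}

Since $C_0^\infty$ is dense in $X$, part (i) implies that for $F\in X$ the
limit $R_0(\lambda+i0)F$ of $R_0(z)F$ as $z\to\lambda$, $\im z>0$, exists
in the weak-$*$ topology of $X^*$. Moreover,
\begin{equation}\label{flux:eq}
\lim_{R\to\infty}\frac1R\int_{|x|<R}|w|^2dx
=\lambda^{-1/2}\im\int w\overline F\,dx,\qquad w=R_0(\lambda+i0)F.
\end{equation}
Indeed, for $F\in C_0^\infty$ this follows from Green's formula and the
radiation condition, and it extends to $X$ by continuity.

\begin{proof}[Proof of Theorem \ref{lap:thm}(i)]
By \eqref{cover:eq},
\begin{equation}\label{embed:eq}
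\|N_4g\|_{X^*}\le C\|g\|_{L^2}\le C\|N_4g\|_X.
\end{equation}
Suppose that \eqref{lap:eq} fails. Since $H$ commutes with complex
conjugation, there are $z_j\to z$ with $\re z_j\in\Lambda$, $\im z_j>0$,
and functions $u_j=(H-z_j)^{-1}g_j$, such that
\[
\|N_4u_j\|_{X^*}=1,\qquad\|N_4g_j\|_X\to0.
\]
Then
\begin{equation}\label{absorb:eq}
\im z_j\,\|u_j\|^2_{L^2}\le C\int N_1g_j\,N_1u_j\,dx\to0.
\end{equation}
In view of \eqref{embed:eq}, the limit $z=\lambda$ is real. By
\eqref{bounded:eq} we may assume that $u_j\to u$ weakly in $H^1_{\loc}$ and
strongly in $L^t_{\loc}$ for all $t<\infty$. The limit satisfies
\eqref{main:eq} in $\R^2$, and $N_4u\in X^*$.

Take $\eta$ from Lemma \ref{mollify:lem} with $\kappa=2$, and put
\begin{gather*}
w_j=\psi_\eta*u_j,\qquad F_j=(-\Delta-z_j)w_j,\\
w=\psi_\eta*u,\qquad F=(-\Delta-\lambda)w.
\end{gather*}
Then $F_j\to F$ locally uniformly. By \eqref{free:eq},
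\[
|F_j|\le C(mN_4u_j+N_4g_j),\qquad|F|\le CmN_4u.
\]
So \eqref{tail:eq} shows that $F_j\to F$ in $X$. As $w_j=R_0(z_j)F_j$, it
follows from \eqref{recover:eq} with $\omega=1$ and Proposition
\ref{is:prop}(i) that $1\le C\|F_j\|_X+o(1)$. Hence $F\ne0$, and therefore
$u\ne0$.

On the other hand, $w=R_0(\lambda+i0)F$, and by \eqref{absorb:eq}
\[
\im\int w\overline F\,dx=\lim_j\,\im\int w_j\overline{F_j}\,dx
=\lim_j\,\im z_j\,\|w_j\|_{L^2}^2=0.
\]
Each derivative of $w$ is bounded by a multiple of $N_1u$. Thus, by
\eqref{flux:eq}, Proposition \ref{is:prop}(ii) applies to $w$. The weight
$\omega_\gamma$ is bounded and $|\nabla\ln\omega_\gamma|\le2$. Using
\eqref{recover:eq} and \eqref{tail:eq}, we obtain
\[
\|\omega_\gamma N_4u\|_{X^*}\le C\|\omega_\gamma mN_4u\|_X
\le\tfrac12\|\omega_\gamma N_4u\|_{X^*}+C',
\]
with $C'$ independent of $\gamma$. Letting $\gamma\to0$, we get
$\jap x^2N_4u\in\CB^*$, so that $u\in L^2$. By \eqref{bounded:eq} also
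$u\in H^1(\R^2)$. This contradicts Theorem \ref{eigen:thm} and proves
\eqref{lap:eq}. Absolute continuity follows by
\cite[Theorem XIII.19]{RS}.
\end{proof}

\subsection{Wave operators}

\begin{proof}[Proof of Theorem \ref{lap:thm}(ii)]
We use Kato's method of smooth perturbations. Let $\Gamma=[P]_{12}^{1/2}$.
The short-range bound on $[P]_{13}$ and H\"older's inequality give
\[
\|N_1(\Gamma g)\|_X\le C\|g\|_{L^2},\qquad
\|\Gamma v\|_{L^2}\le C\|N_1v\|_{X^*}.
\]
Hence $\Gamma(H-z)^{-1}\Gamma$ is uniformly bounded for $z$ as in
\eqref{lap:eq}. By \cite[Theorem XIII.30]{RS},
\begin{equation}\label{smooth:eq}
\int_\R\|\Gamma e^{-itH}\Pi(\Lambda)g\|^2dt\le C_\Lambda\|g\|^2.
\end{equation}
The same holds for $H_0$ and its spectral measure $\Pi_0$, because
\eqref{lap:eq} is valid for $H_0$ too.

Put $\CQ[v]=\int(|Q||\nabla v|^2+P|v|^2)dx$. For $v$ in the domain of $H^2$
apply \eqref{strength:eq} with $z=0$ and $g_0=-\rho Hv$, estimating $Hv$ in
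$L^\infty$ by \eqref{bounded:eq}. Integrating over the centre of the disc,
we find
\[
\CQ[v]\le C\sum_{j=0}^2\int m\,(N_8H^jv)^2dx
\le C\sum_{j=0}^2\|\Gamma H^jv\|^2.
\]
The same inequality holds with $H_0$ in place of $H$, by the interior
$C^1$-estimate for the Laplacian.

Let $u(t)=e^{-itH}\Pi(\Lambda)u_0$ and $v(t)=e^{-itH_0}\Pi_0(\Lambda)v_0$.
By \eqref{smooth:eq},
\[
\int_\R\CQ[u]\,dt\le C\|u_0\|^2,\qquad
\int_\R\bigl(\CQ[v]+\CQ[H_0v]\bigr)dt\le C\|v_0\|^2.
\]
Furthermore,
\[
\frac d{dt}\int\rho v\overline u\,dx
=i\int\bigl(Q\nabla v\cdot\overline{\nabla u}+Vv\overline u
-(\rho-1)(H_0v)\overline u\bigr)dx.
\]
The right-hand side is bounded by $C(\CQ[v]+\CQ[H_0v])^{1/2}\CQ[u]^{1/2}$.
By the Cauchy--Schwarz inequality in $t$, the operators
$\Pi(\Lambda)e^{itH}\mathcal Je^{-itH_0}\Pi_0(\Lambda)$ and their adjoints
converge strongly as $t\to\pm\infty$.

It remains to remove the projections on the left. As $|x|\to\infty$, the
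norms of $Q$ and $\rho-1$ in $L^t(D(x,1))$ tend to zero for all $t<\infty$,
and the norm of $V$ does so for some $t>1$. Hence the map
\[
v\mapsto(\rho-1)H_0v+\dv(Q\nabla v)-Vv
\]
is compact from $H^2$ to $H^{-1}$. By the resolvent identity, the operator
$\phi(H)\mathcal J-\mathcal J\phi(H_0)$ is compact for $\phi(t)=(t+t_0)^{-1}$
with a large $t_0$. By the Stone--Weierstrass theorem it is compact for all
$\phi\in C_0^\infty(\R)$.

Suppose that the spectral supports of $u_0,v_0$ lie in the interior of
$\Lambda$. Choose a real $\phi$ which is supported in $\Lambda$ and equals
$1$ on these supports. By absolute continuity, $u(t)$ and $v(t)$ tend to
zero weakly. Therefore
\[
\mathcal Jv(t)=\phi(H)\mathcal Jv(t)+o(1),\qquad
\mathcal J^*u(t)=\phi(H_0)\mathcal J^*u(t)+o(1).
\]
By density, $W_\pm$ exist, their ranges lie in that of $\Pi((0,\infty))$,
and on the latter subspace $W_\pm^*$ is the strong limit of
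$e^{itH_0}\mathcal J^*e^{-itH}$. Finally, $\mathcal J^*\mathcal J-1$ and
$\mathcal J\mathcal J^*-1$ act as multiplication by $\rho-1$, which is
compact from $H^1$ to $L^2$. Hence $W_\pm$ are isometric, and $W_\pm^*$ are
isometric on the range of $\Pi((0,\infty))$.
\end{proof}

\section{Quasi-conformal maps}\label{qc:sect}

It remains to prove Theorem \ref{change:thm}. We identify $\R^2$ with $\C$,
and write $\partial,\bar\partial$ for the complex derivatives.

\subsection{Principal solutions}

Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms,
that is, the convolutions with $1/(\pi x)$ and $-1/(\pi x^2)$. The operator
$\mathcal S$ is bounded in $L^t$ for $1<t<\infty$, and its norm
$\|\mathcal S\|_t$ is continuous in $t$ and equals $1$ for $t=2$. The
following facts can be found in \cite[Chs.~3, 5 and 13]{AIM}.

\begin{prop}\label{qc:prop}
Let $|\nu|\le k<1$.
\begin{itemize}
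\item[(i)] If $\nu$ has compact support, then the equation
$\bar\partial f=\nu\,\partial f$ has a homeomorphic solution, called the
principal one, of the form
\[
f(x)=x+\mathcal Ch(x),\qquad
h=\bar\partial f=(1-\nu\mathcal S)^{-1}\nu,\qquad
\partial f=1+\mathcal Sh.
\]
\item[(ii)] If two quasi-conformal homeomorphisms $f_1,f_2$ satisfy this
equation in an open set $D$, then $f_1\circ f_2^{-1}$ is holomorphic in
$f_2(D)$.
\item[(iii)] A locally bounded sequence of quasi-conformal homeomorphisms of
$\C$ with $|\bar\partial f|\le k|\partial f|$ has a subsequence which
converges locally uniformly, either to a constant or to a map of the same
class. Along this subsequence the derivatives converge weakly in
$L^2_{\loc}$, and the Jacobians converge as distributions.
\item[(iv)] There are $t>1$ and $C$, depending on $k$ only, such that
every map of this class satisfies
$\|J_f\|_{L^t(D(x,1))}\le C\mes f(D(x,2))$.
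\end{itemize}
\end{prop}

\subsection{Maps with decaying dilatation}

\begin{thm}\label{qc:thm}
Let $|\mu|\le k<1$ and $\mu\in\CM(3/2,1)$. Then for every sufficiently
large $R$ there is a quasi-conformal homeomorphism $f$ of $\C$ with
$f(0)=0$ and
\[
\bar\partial f=\mathbf 1_{\{|x|>R\}}\,\mu\,\partial f,
\]
which has properties \textup{(ii)--(iv)} of Theorem \ref{change:thm}.
\end{thm}

\begin{proof}
Fix $r\in(2,11/5]$ such that $k\|\mathcal S\|_r<1$. Put
\[
d=[\mathbf 1_{\{|x|>R\}}\mu]_4,\qquad
d^*(x)=\int\frac{d(y)}{\jap{x-y}^2}\,dy,\qquad
\sigma=\sup d+\sup d^*.
\]
We have $d\le a_0+C\jap x^{-1}$ with a fixed $a_0\in L^{3/2}\cap L^\infty$,
and $d=0$ for $|x|<R-4$. Hence $d\to0$ in $L^{3/2}+L^3$ as $R\to\infty$.
Since $[\mu]_4$ tends to zero at infinity, $d\to0$ uniformly as well.
Therefore $\sigma\to0$, and we may assume $\sigma$ to be as small as needed.

Let $\nu=\mathbf 1_{\{R<|x|<T\}}\mu$, let $f$ be the corresponding principal
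solution, and let $h=\bar\partial f$. As $f(x)-x$ is bounded, the number
\[
L=\sup_{|x-y|\le4}|f(x)-f(y)|
\]
is finite. In Steps I--III the constants depend on $k$ only.

\underline{Step I.} Fix $x$ and write $D_j=D(x,j)$. Let $f_x$ be the
principal solution for the coefficient $\nu_x=\mathbf 1_{D_4}\nu$. Since
$\|\nu_x\|_{L^t}\le d(x)^{1/t}$, Proposition \ref{qc:prop}(i) gives
\[
\|\bar\partial f_x\|_{L^t}+\|\partial f_x-1\|_{L^t}\le Cd(x)^{1/t},
\qquad t=2,\ r.
\]
By the identity $\bar\partial f_x=\nu_x+\nu_x(\partial f_x-1)$ and
H\"older's inequality, the bound for $\bar\partial f_x$ holds for $t=1$ and
$t=r/2$ as well.

Since $r>2$, we have $|f_x(y)-y|\le Cd(x)^{1/r}\le1/4$ for all $y$.
Therefore $f_x(D_4)\supset D_{15/4}$ and $f_x(D_3)\subset D_{13/4}$. The
function $\Phi=f\circ f_x^{-1}$ is holomorphic in $D_{15/4}$, and there
$|\Phi-f(x)|\le L$. By Cauchy's estimate, $|\Phi'|\le2L$ on $f_x(D_3)$.
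Thus $|h|\le2L|\bar\partial f_x|$ in $D_3$, and
\begin{equation}\label{near:eq}
\|h\|_{L^t(D_3)}\le CL\,d(x)^{1/t},\qquad t=1,\ r/2,\ 2,\ r.
\end{equation}
Using the case $t=1$ for all centres, we also get
\begin{equation}\label{far:eq}
\int\frac{|h(y)|}{\jap{x-y}^2}\,dy
\le C\int\frac{[h]_1(y)}{\jap{x-y}^2}\,dy\le CL\,d^*(x).
\end{equation}

\underline{Step II.} Let $|x-y|\le1$. Split $h$ into its parts inside and
outside $D_3$. By \eqref{near:eq} with $t=r$ and \eqref{far:eq},
\begin{equation}\label{step:eq}
|f(x)-f(y)-(x-y)|=|\mathcal Ch(x)-\mathcal Ch(y)|\le CL\sigma^{1/r}.
\end{equation}
Hence $L\le4+4CL\sigma^{1/r}$. For small $\sigma$ this gives $L\le5$, and
then the right-hand side of \eqref{step:eq} is at most $1/10$. Dividing an
arbitrary segment into pieces of length at most one, we obtain property
(ii).

\underline{Step III.} We have
\[
J_f-1=2\re\mathcal Sh+|\mathcal Sh|^2-|h|^2.
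\]
By \eqref{far:eq}, $|\mathcal Sh-\mathcal S(\mathbf 1_{D_3}h)|\le Cd^*(x)$
in $D_1$. Now use the boundedness of $\mathcal S$ in $L^{r/2}$ and in $L^2$,
together with \eqref{near:eq}. Since $d,d^*\le1$, this yields
\begin{equation}\label{jacobian:eq}
[J_f-1]_1\le C(d^{2/r}+d^*).
\end{equation}

\underline{Step IV.} The bounds obtained do not depend on $T$. Replace $f$
by $f-f(0)$ and let $T\to\infty$. By property (ii) and Proposition
\ref{qc:prop}(iii), a subsequence converges to a quasi-conformal
homeomorphism which solves the required equation and satisfies (ii). The
inequality \eqref{jacobian:eq} persists, because the total variation on an
open disc is lower semicontinuous.

Since $2/r\ge10/11$, we have $a_0^{2/r}\in L^{7/4}$, and
$d^{2/r}\le a_0^{2/r}+C\jap x^{-3/4}$. By Young's inequality
$a_0*\jap x^{-2}\in L^{7/4}$, while
\[
\int\jap y^{-1}\jap{x-y}^{-2}dy\le C\jap x^{-1}\ln(2+|x|)
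\le C\jap x^{-3/4}.
\]
Thus \eqref{jacobian:eq} implies (iii). Finally, by (ii) the sets
$f^{-1}(D(y,2))$ have uniformly bounded measure. So (iv) follows from
Proposition \ref{qc:prop}(iv), applied to $f^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{change:thm}]
Regard $\xi=\nabla u$ and $\zeta=A\nabla u$ as complex numbers, and put
\[
\mu=\frac{\xi-\zeta}{\bar\xi+\bar\zeta}
\]
at the points of $\Omega$ where $\xi\ne0$. Elsewhere put $\mu=0$. By
\eqref{coef:eq},
\[
|\xi+\zeta|^2-|\xi-\zeta|^2=4A\nabla u\cdot\nabla u\ge C^{-1}|\xi+\zeta|^2,
\qquad|\xi+\zeta|\ge|\xi|.
\]
Hence $|\mu|\le k<1$ and $|\mu|\le|A-I|$. In particular
$\mu\in\CM(3/2,1)$. Let $f$ be the map of Theorem \ref{qc:thm}, with
$R>R_0$. Only (i) remains to be checked.

Let $B$ be the matrix of the real-linear map $y\mapsto\mu\bar y$. It is
symmetric, and $B^2=|\mu|^2I$. The definition of $\mu$ means that
\[
(I+B)A\nabla u=(I-B)\nabla u.
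\]
For $|x|>R$ we have $Df=O(I+B)$, where $O$ is the matrix of multiplication
by $\partial f$. Since $O^TO=|\partial f|^2I$,
\begin{align*}
Df^TDf\,A\nabla u&=|\partial f|^2(I+B)(I-B)\nabla u\\
&=|\partial f|^2(1-|\mu|^2)\nabla u=J_f\nabla u.
\end{align*}
This is (i).
\end{proof}

\end{document}
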